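# Lieb–Thirring inequalities for complex potentials: the threshold is γ = 1/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** Frank, Laptev, Lieb and Seiringer proved a Lieb–Thirring inequality with exponent $\gamma\ge1$ for the eigenvalues of $-\Delta+V$, $V$ complex, outside a cone around the positive axis. They conjectured that it holds for every $\gamma$ allowed for real potentials. We prove it for $\gamma>1/2$ and disprove it for $\gamma<1/2$, even for negative eigenvalues. In particular, the Cwikel–Lieb–Rozenblum bound fails. In dimensions $d\ge2$, every sequence of negative numbers with $\sum|E_j|^{1/2}<\infty$ consists of eigenvalues of a single potential $V=O(\langle x\rangle^{-2})$. We also determine, up to its boundary, the full range of exponents for which eigenvalue sum bounds of Frank–Sabin type hold.

## 1. Introduction and results

Unless stated otherwise, $d\ge1$ and $\gamma>0$, with $\gamma\ge1/2$ if $d=1$. Put $q=\gamma+d/2$. For $V\in L^q(\mathbb R^d;\mathbb C)$, let $E_j$ be the eigenvalues of $-\Delta+V$ in $\mathbb C\setminus[0,\infty)$, repeated according to algebraic multiplicity. Write
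$$\delta(z)=\operatorname{dist}(z,[0,\infty)),\qquad \theta(z)=\delta(z)/|z|.$$

### Previous results

Keller-type bounds for a single eigenvalue were proved in [AAD, F1, F2], and their range is sharp by [BC]. Mizutani and Schiavone [MS] transferred them to Dirac operators with rigid potentials. The corresponding problem for sums of eigenvalues has remained open.

Frank, Laptev, Lieb and Seiringer [FLLS] proved, for $\gamma\ge1$,
$$\sum_{\theta(E_j)\ge t}|E_j|^\gamma\le C_{\gamma,d}\,t^{-q}\int|V|^q,\qquad 0<t\le1. \tag{1.1}$$
They conjectured that their estimates hold whenever the self-adjoint inequality does, which includes $\gamma=0$ for $d\ge3$. Such an extension was announced in early versions of [BP2]. The current version withdraws the underlying abstract estimate and records the Schrödinger case as open.

More generally, one asks for which $\alpha>0$ and $\beta\in\mathbb R$ there is a constant $C$, independent of $V$, such that
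$$\sum_j|E_j|^\alpha\,\theta(E_j)^\beta\le C\Big(\int|V|^q\Big)^{\alpha/\gamma}. \tag{1.2}$$
The best known results are these.

- Inequality (1.2) holds for $\alpha=\gamma\ge1$ and $\beta>q$ [DHK]. It fails for $\alpha=\gamma$ and $\beta\le q$ [BS, BPS, BP1].
- For $d\ge2$, it holds with $(\alpha,\beta)=(\frac12,1)$ if $\gamma<\frac d{4d-2}$. It holds with $\alpha>\frac{(d-1)\gamma}{d/2-\gamma}$ and $\beta=1$ if $\frac d{4d-2}\le\gamma\le\frac12$ [FS].
- Truncated versions, for example with $\alpha=\beta>2\gamma>1$, are in [F2].

Cuenin and Frank ask whether the bound of [DHK] holds for $\gamma<1$ [CF, Question 1]. They also ask which known cases of (1.2) are sharp and whether the range can be enlarged [CF, Question 3].

### New results

**Theorem A.**

1. Inequality (1.1) holds for all $d\ge1$ and $\gamma>1/2$.
2. If $d\ge2$ and $0<\gamma<1/2$, or if $d\ge3$ and $\gamma=0$, no inequality $\sum_{E_j<0}|E_j|^\gamma\le C\int|V|^q$ holds.

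Part 2 follows from two stronger statements.

**Theorem B.** Let $d\ge2$ and $k_0\in\mathbb R$, and let $t_j>0$ satisfy $\rho:=|k_0|+\sum_jt_j<\infty$. There is a potential with
$$|V(x)|\le C_d\,(|x|+\rho^{-1})^{-2}$$
such that every $(k_0+it_j)^2$ is an eigenvalue of $-\Delta+V$.

This potential lies in $L^q$ for all $q>d/2$. Taking $k_0=0$ and using [FS] for the converse gives a characterization: *a set of negative numbers $\{E_j\}$ consists of eigenvalues of some $V=O(\langle x\rangle^{-2})$ if and only if $\sum|E_j|^{1/2}<\infty$.*

**Theorem C.** Let $d\ge3$. There is $V_0\in C_c^\infty(\mathbb R^d)$ with the following property. For all $N$ and $\varepsilon>0$, some $V\in C_c^\infty$ with $|V-V_0|\le\varepsilon\langle x\rangle^{-d-1}$ has at least $N$ distinct negative eigenvalues.

Thus no function of the $L^p$ norms of $V$, $1\le p\le\infty$, that is bounded on bounded sets controls the number of negative eigenvalues.

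For the general inequality, define
$$\beta_*(\alpha)=\max\Big\{1+\big(\gamma-\tfrac12\big)_+\frac\alpha\gamma,\ \ d+\big(\gamma-\tfrac d2\big)\frac\alpha\gamma\Big\}.$$

**Theorem D.**

1. Inequality (1.2) holds if $\alpha\ge\gamma$, $\alpha>1/2$ and $\beta>\beta_*(\alpha)$.
2. If (1.2) holds, then $\alpha\ge\gamma$, $\alpha\ge1/2$ and $\beta\ge\beta_*(\alpha)$.

Since $\beta_*(\gamma)=q$, this answers Question 1 of [CF] for every $\gamma\ne1/2$. It determines the range in Question 3, for untruncated sums, up to its boundary. It also shows that the exponents of [FS] are optimal.

**What is not settled.** We do not decide the case $\alpha=\gamma=1/2$, nor in general the other boundary cases of Theorem D. For $1/2\le\gamma<1$ we do not treat the variants in [FLLS] that have $(\operatorname{Re}V)_-$ in place of $|V|$. For $\gamma<1/2$ those variants are false by Theorem A.

**Dirac operators.** Let $d=3$, $m>0$ and let $v$ be bounded. The operator
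$$\begin{pmatrix}-i\sigma\cdot\nabla&m\\ m+v&i\sigma\cdot\nabla\end{pmatrix}$$
is a Dirac operator whose potential satisfies the rigidity assumption RA(ii) of [MS]. Eliminating the second component shows that $z$ is an eigenvalue exactly when $z^2-m^2$ is an eigenvalue of $-\Delta+mv$. Our results therefore apply to the numbers $z_j^2-m^2$.

**Methods and credit.** The upper bounds combine the determinant method of [BGK, DHK, FS] with a Carleman-type formula and with Lieb and Thirring's device of splitting $V$ at the energy. The counterexamples use null vectors: $e\in\mathbb C^d\setminus\{0\}$ with $e\cdot e=0$. Accumulation of eigenvalues at a positive energy goes back to Pavlov [P]. Triangular potentials, and subharmonicity in a coupling constant, were used for resonances by Christiansen [C1, C2]. The tubes in Section 6 come from [BC]. The necessity of the second term in $\beta_*$ can also be deduced from [BP1].

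The product $x\cdot y$ is always bilinear. Auxiliary notation in Sections 4–6 is local to each section.

## 2. A Jensen formula in a sector

Let $R_0(z)=(-\Delta-z)^{-1}$ and $K(z)=\sqrt V R_0(z)\sqrt{|V|}$, where $\sqrt V=V/\sqrt{|V|}$. For operators, $\|\cdot\|_p$ is the Schatten norm.

If $K(z)$ lies in the Schatten class of integer order $n\ge2$, then $D_n(z)=\det_n(1+K(z))$ is holomorphic on $\mathbb C\setminus[0,\infty)$. Its zeros are the $E_j$, with multiplicity [F2, Lemma 3.2 and Proposition 4.1]. Let $\mu_i$ be the eigenvalues of $K(z)$. The product formula for $\det_n$ and Weyl's inequality [S] give
$$\log|D_n|\le C\sum_i\min(|\mu_i|^{n-1},|\mu_i|^n)\le C\|K\|_p^p,\qquad n-1\le p\le n. \tag{2.1}$$
They also give $|\log D_n|\le C\|K\|_n^n$ when $\|K\|\le1/2$.

The operator $\widetilde K=|R_0|^{1/2}V|R_0|^{1/2}\,(R_0/|R_0|)$ is linear in $V$ and has the same nonzero eigenvalues as $K$. Apply the Kato–Seiler–Simon inequality [S, Theorem 4.1] to $|V|^{1/2}|R_0|^{1/2}$. For $p>\max(1,d/2)$ this gives
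$$\|K\|_p^p+\|\widetilde K\|_p^p\le C\int\frac{d\xi}{|\xi^2-z|^p}\int|V|^p\le C\,\theta(z)^{1-p}|z|^{d/2-p}\int|V|^p. \tag{2.2}$$
For $p=d=1$ the same holds with an extra factor $\log(2/\theta)$.

Let $\alpha>1/2$, and take $\tau\in(0,1)$ so small that
$$\lambda:=\frac{\pi}{2\pi-2\tau}<\alpha.$$
This is where the threshold $1/2$ enters. Let $S_\tau=\{re^{i\phi}:r>0,\ \tau\le\phi\le2\pi-\tau\}$. Put $h(\phi)=\sin\lambda(\phi-\tau)$ on $[\tau,2\pi-\tau]$ and $h=0$ elsewhere. Define the positive measure
$$dm(\phi)=(\alpha^2-\lambda^2)h(\phi)\,d\phi+\lambda(\delta_\tau+\delta_{2\pi-\tau}).$$

**Lemma 1.** Let $V$ be bounded with compact support, and let $n>\alpha+d/2$. Suppose that
$$\log|D_n(z)|\le C|z|^{-\alpha'}\quad\text{on }S_\tau,\text{ for some }\alpha'<\alpha. \tag{2.3}$$
Then, with absolute convergence,
$$2\pi\sum_j|E_j|^\alpha h(\arg E_j)=\int\!\!\int_0^\infty\log|D_n(re^{i\phi})|\,r^{\alpha-1}\,dr\,dm(\phi). \tag{2.4}$$
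Hypothesis (2.3) is automatic if $n=\lfloor\alpha+d/2\rfloor+1$.

*Proof.* Put $u=\log|D_n|$. By (2.2), $\log D_n=O(|z|^{d/2-n})$ at infinity in $S_{\tau/2}$. Cauchy's estimate gives $\nabla u=O(|z|^{d/2-n-1})$ in $S_\tau$.

Let $g_\varepsilon(r)=(r^\alpha-\varepsilon^{\alpha-\lambda}r^\lambda)_+$ and $f(r)=\int u(re^{i\phi})h(\phi)\,d\phi$. The function $g_\varepsilon h$ vanishes on the boundary of $S_\tau\cap\{r\ge\varepsilon\}$, and its Laplacian inside is $(\alpha^2-\lambda^2)r^{\alpha-2}h$. Green's formula, with no contribution from infinity, gives
$$\begin{aligned}2\pi\sum_jg_\varepsilon(|E_j|)h(\arg E_j)={}&(\alpha^2-\lambda^2)\int_\varepsilon^\infty f(r)r^{\alpha-1}dr+(\alpha-\lambda)\varepsilon^\alpha f(\varepsilon)\\&+\lambda\int_\varepsilon^\infty\big(u(re^{i\tau})+u(re^{-i\tau})\big)g_\varepsilon(r)\frac{dr}r.\end{aligned}$$
The left side is nonnegative, and all weights on the right are nonnegative. By (2.3) and the decay at infinity, the contribution of $u_+$ stays bounded as $\varepsilon\to0$. Hence so does that of $u_-$. The integral in (2.4) therefore converges absolutely, and $\varepsilon^\alpha f(\varepsilon)\to0$ along a sequence. Passing to the limit gives (2.4).

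For the last claim, put $p=\alpha+d/2$ and choose $\max(1,d/2)<p'<p$. Then $u\le C\|K\|_{p'}^p\le C|z|^{-p(1-d/(2p'))}$ on $S_\tau$, and $p(1-d/(2p'))<\alpha$. ∎

## 3. Proof of Theorems A(1) and D(1)

We may assume that $V$ is bounded with compact support. Indeed, the determinants for the truncations $V1_{\{|x|+|V|\le k\}}$ converge locally uniformly, so Hurwitz's theorem and Fatou's lemma give the general case.

Suppose that Lemma 1 applies and that, for some $\beta'\ge1$ and all $\phi\in(0,2\pi)$,
$$\int_0^\infty\log_+|D_n(re^{i\phi})|\,r^{\alpha-1}dr\le A\,\theta(e^{i\phi})^{1-\beta'}. \tag{3.1}$$
The right side of (2.4) is then at most $CA\tau^{1-\beta'}$. Moreover, $h(\arg z)\ge c\tau$ when $\theta(z)\ge2\tau$. Therefore
$$\sum_{\theta(E_j)\ge t}|E_j|^\alpha\le CA\,t^{-\beta'} \tag{3.2}$$
for small $t$, and by monotonicity for all $t\le1$. Summing over dyadic $t$ bounds the left side of (1.2) by $CA$ for every $\beta>\beta'$.

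### The case $\alpha=\gamma>1/2$

For $\gamma\ge1$, (1.1) is in [FLLS]. Let $1/2<\gamma<1$, so that $q$ is not an integer. Put $n=\lceil q\rceil$, choose $p$ with $\max(n-1,d/2)<p<q$, and set $\Phi(s)=\min(s^p,s^n)$.

The function $\Phi$ is comparable to the convex function $\int_0^s\min(\sigma^{p-1},\sigma^{n-1})\,d\sigma$. So (2.1) and Weyl's inequality give $\log|D_n|\le C\sum_i\Phi(s_i(\widetilde K))$, where the $s_i$ are singular values.

Split $\widetilde K=\widetilde K_1+\widetilde K_2$ according to $V=V1_{\{|V|>\delta(z)\}}+V1_{\{|V|\le\delta(z)\}}$. Since $s_{2i-1}(\widetilde K)\le s_i(\widetilde K_1)+s_i(\widetilde K_2)$, (2.2) yields
$$\log|D_n(z)|\le C\big(\|\widetilde K_1\|_p^p+\|\widetilde K_2\|_n^n\big)\le C\theta|z|^{d/2}\int\Phi\Big(\frac{|V(x)|}{\theta|z|}\Big)dx.$$
Because $p<q<n$, we have
$$\int_0^\infty\theta\, r^{q-1}\,\Phi\Big(\frac{v}{\theta r}\Big)dr=C\theta^{1-q}v^q\qquad(v\ge0).$$
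Thus (3.1) holds with $\beta'=q$ and $A=C\int|V|^q$, and (3.2) is (1.1). This proves Theorem A(1), and Theorem D(1) for $\alpha=\gamma$.

### The case $\alpha>\max(\gamma,1/2)$

Put $M=|z|^{-\gamma}\int|V|^q$. We use the known bound
$$\|K\|_{p_*}\le C\,\theta^{-(\gamma-1/2)_+/q}M^{1/q},\qquad p_*=\begin{cases}2q,&\gamma\ge1/2,\\[2pt] \frac{(d-1)q}{d-q},&\gamma<1/2.\end{cases} \tag{3.3}$$
This is [F2, Proposition 2.1] and [FS, Theorem 12], except when $d=2$ and $\gamma<1/3$.

In that case the resolvent kernel is bounded by $C(|z|^{1/2}|x-y|)^{-2\gamma/q}$, and the Hardy–Littlewood–Sobolev inequality gives $\|K\|_2\le CM^{1/q}$. This suffices, since below we only use exponents $p>q/(2\gamma)$, and here $q/(2\gamma)>2$.

For $q\le p\le p_*$, interpolate by Hölder's inequality between (3.3) and (2.2) at exponent $q$. For $p\ge p_*$, use monotonicity of Schatten norms. We obtain
$$\|K\|_p^p\le C\,\theta^{1-\beta_*(p\gamma/q)}M^{p/q}\qquad\text{for }p\ge q,\ \ p\gamma/q>1/2. \tag{3.4}$$
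When $q=1$ there is an extra power of $\log(2/\theta)$, which is absorbed below.

Fix $\beta_*(\alpha)<\beta'<\beta$. Suppose first that $p=q\alpha/\gamma$ is not an integer. Put $n=\lceil p\rceil$; then $n>\alpha+d/2$. For $p_1<p<p_2$ close enough to $p$, (2.1) and (3.4) give
$$\log|D_n|\le C\theta^{1-\beta'}\min(M^{p_1/q},M^{p_2/q}).$$
This implies (2.3), and (3.1) with $A=C(\int|V|^q)^{\alpha/\gamma}$. Hence (1.2) holds. If $p$ is an integer, apply the result with $\alpha\pm\varepsilon$ and use the Cauchy–Schwarz inequality. ∎

## 4. Prescribing eigenvalues: proof of Theorem B

By scaling, it suffices to treat one value $\rho\in(0,1]$ depending only on $d$. We choose it at the end. Until then, constants are independent of $\rho$, $k_0$ and $(t_j)$. Put $\kappa_j=t_j-ik_0$, so that the desired eigenvalues are $-\kappa_j^2$.

We will reduce the eigenvalue equation on odd functions to the singularity of a complex symmetric $d\times d$ matrix. We then prescribe this matrix at all the points $\kappa_j$ at once, by an inverse function theorem in an algebra of sequences.

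### 4.1. The algebra

The weight $\omega(t)=(1+t)(1+\rho t)$ satisfies
$$\omega(s+t)\le\omega(s)\omega(t),\qquad \omega(at)\le a^2\omega(t)\quad(a\ge1).$$
Let $\mathcal A$ be the space of sequences
$$f_j=\int_{[0,\infty)}e^{-\kappa_jt}\,d\mu(t),\qquad \|f\|=\inf_\mu\int\omega\,d|\mu|<\infty,$$
where $\mu$ runs over the complex measures representing $f$. It is the quotient of a convolution algebra by a closed ideal. Hence it is a unital Banach algebra under pointwise multiplication, and $|f_j|\le\|f\|$. We write $\kappa$ for the sequence $(\kappa_j)$.

**Lemma 2.** We have $\kappa\in\mathcal A$, $\|\kappa\|\le C$ and $\|\kappa^2\|\le C\rho$. Every $f\in\mathcal A$ can be written as
$$f_j=\int_1^\infty e^{-2\kappa_jr}w(r)\,dr,\qquad \int|w|\omega+\sup|w|\omega\le C\|f\|. \tag{4.1}$$

*Proof.* Put $\tau_j=t_j/\rho$, so that $\sum\tau_j\le1$, and let
$$B(u)=\prod_j\frac{u-\tau_j}{u+\tau_j},\qquad b(u)=\Big(\frac u{u+1}\Big)^7B(u).$$
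Then $|b|\le1$ in the right half-plane. From $B'/B=\sum2\tau_j/(u^2-\tau_j^2)$ we get $|B^{(l)}(iy)|\le C|y|^{-2l}$ for real $0<|y|\le3$ and $l\le3$. Hence $b$ is $C^3$ on the imaginary axis, with uniform bounds. On $|u|\ge2$, including infinity, $b$ is holomorphic and uniformly bounded, and $b(\infty)=1$.

For $l=1,2$, the function $F_l(u)=(u-ik_0/\rho)^l(1-b(u))^3$ therefore lies in the Hardy space $H^2$ of the right half-plane. Its boundary function has three derivatives in $L^2$, with uniform bounds. By the Paley–Wiener theorem and the Cauchy–Schwarz inequality,
$$F_l(u)=\int_0^\infty e^{-ut}\phi_l(t)\,dt,\qquad\int(1+t)^2|\phi_l(t)|\,dt\le C.$$
Since $F_l(\tau_j)=(\kappa_j/\rho)^l$, the sequence $\kappa^l$ is represented by the measure $\rho^{l+1}e^{-ik_0t}\phi_l(\rho t)\,dt$. Its weighted norm is at most $C\rho^{l-1}$.

For (4.1), note that $(1+\kappa)e^{2\kappa}f\in\mathcal A$. Represent it by a measure $\mu$ with $\int\omega\,d|\mu|\le C\|f\|$. Then $f$ is represented by the density
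$$v(t)=\int_{s\le t-2}e^{-(t-2-s)}\,d\mu(s).$$
Take $w(r)=2v(2r)$. The bounds follow from the submultiplicativity of $\omega$. ∎

### 4.2. The model operator

Let $\mathfrak h$ be the space of odd functions in $L^2(\mathbb S^{d-1})$, and let $A=-\Delta_{\mathbb S^{d-1}}-(d-1)$ on $\mathfrak h$. Write its eigenvalues as $\nu^2-\frac14$ with $\nu>0$. On the linear functions, which we identify with $\mathbb C^d$, we have $\nu=\frac12$. Let $P$ be the orthogonal projection onto them. All other eigenvalues have $\nu>2$.

Under $u(r)=r^{(d-1)/2}\psi(r\,\cdot)$, the operator $-\Delta$ on odd functions becomes
$$L+\frac{d^2-1}{4r^2},\qquad L=-\partial_r^2+\frac A{r^2}.$$
Take the Friedrichs realization of $L$ in $L^2(\mathbb R_+;\mathfrak h)$. For a number $\kappa$ with positive real part, let $g_\kappa(r,r')$ be the operator-valued kernel of $(L+\kappa^2)^{-1}$. Write $r_<=\min(r,r')$ and $r_>=\max(r,r')$. Then $Pg_\kappa=\kappa^{-1}\sinh(\kappa r_<)e^{-\kappa r_>}P$.

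**Lemma 3.** We have $g_\kappa(r,r')=\int_0^\infty e^{-\kappa t}k(t;r,r')\,dt$, where
$$\int_0^\infty\|k(t;r,r')\|\,(1+t/r_>)^2\,dt\le C_0\,r_<. \tag{4.2}$$

*Proof.* Here $k$ is the kernel of $\sin(t\sqrt L)/\sqrt L$. Put $x=(t^2-r^2-r'^2)/(2rr')$. The classical formula for this kernel ([W, §13.46], [CT]) reads, in the channel $\nu$,
$$k_\nu=\begin{cases}0,&x<-1,\\ \frac12P_{\nu-1/2}(-x),&|x|<1,\\ \frac{\cos\pi\nu}{\pi}Q_{\nu-1/2}(x),&x>1.\end{cases}$$
The Legendre functions are given by
$$P_{\nu-\frac12}(\cos a)=\frac2\pi\int_0^a\frac{\cos\nu s\,ds}{\sqrt{2\cos s-2\cos a}},\qquad Q_{\nu-\frac12}(\cosh a)=\int_a^\infty\frac{e^{-\nu s}\,ds}{\sqrt{2\cosh s-2\cosh a}}.$$
The third case vanishes for $\nu=\frac12$. Hence $\|k\|\le P_{-1/2}(-x)$ for $|x|<1$ and $\|k\|\le Q_{3/2}(x)$ for $x>1$. This majorant is bounded on $(-1,0]$, has a logarithmic singularity at $x=1$, and is $O(x^{-5/2})$ at infinity.

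The range $-1<x\le0$ is a $t$-interval of length at most $2r_<$ on which $t\le2r_>$. For $x>0$ we have $dt\le r_<\,dx$ and $t^2\le2(1+x)r_>^2$. These facts give (4.2). ∎

### 4.3. The background potential

Fix a smooth positive function $\varphi_1$ on $(0,\infty)$, equal to $r^{(d+1)/2}$ near $0$ and to $1$ on $[1,\infty)$. For $0<r_0<1/2$ put
$$\varphi(r)=\varphi_1(r/r_0),\qquad U=\frac{\varphi''}\varphi-\frac{d^2-1}{4r^2}.$$
The radial potential $U$ is smooth, vanishes near the origin, and is $O(r^{-2})$. On odd functions, $-\Delta+U$ becomes $L+\varphi''/\varphi$, which agrees with $L$ for $r\ge r_0$.

Let $m_\nu(\zeta)$ be the logarithmic derivative at $r=1$ of the regular solution of $(L+\varphi''/\varphi+\zeta)f=0$ in the channel $\nu$. For $\nu>2$, let $m_\nu^0(\zeta)$ be the same quantity for $L+\zeta$. Let $\Lambda(\zeta)$ act as $m_\nu-m^0_\nu$ in the channels $\nu>2$, and as $0$ on $P\mathfrak h$.

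**Lemma 4.** In a disc around $0$ depending on $r_0$, the function $m_{1/2}$ is holomorphic, and $\Lambda$ is holomorphic with values in the bounded operators on $\mathfrak h$. Moreover, $m_{1/2}(0)=0$, and $\|\Lambda(0)\|\to0$ as $r_0\to0$.

*Proof.* Let $f_\nu$ be the regular solution at $\zeta=0$ that is positive near $0$. The identity
$$(f_\nu'\varphi-f_\nu\varphi')'=(\nu^2-\tfrac14)r^{-2}f_\nu\varphi$$
shows that $f_\nu/\varphi$ is positive and nondecreasing. Normalize $f_\nu(1)=1$. Then $0<f_\nu\le\varphi$ on $(0,1]$. Also $f_{1/2}=\varphi$, so $m_{1/2}(0)=0$.

Let $H_\nu$ be the channel operator on $(0,1)$ with a Dirichlet condition at $1$. It has discrete spectrum, and the positivity of $\varphi$ on $(0,1]$ gives $H_\nu\ge H_{1/2}\ge\zeta_1$ for some $\zeta_1>0$. Green's formula gives
$$m_\nu(\zeta)-m_\nu(0)=\zeta\big\langle f_\nu,\ f_\nu-\zeta(H_\nu+\zeta)^{-1}f_\nu\big\rangle.$$
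This is holomorphic and bounded on $|\zeta|<\zeta_1/2$, uniformly in $\nu$. The same argument applies to $m^0_\nu$, with $r^{\nu+1/2}$ in place of $f_\nu$.

Let $\nu>2$. Since $f_\nu(r_0)>0$ and $f_\nu'(r_0)\ge0$, on $[r_0,1]$ the function $f_\nu$ is a positive multiple of
$$(r/r_0)^{1/2+\nu}+b\,(r/r_0)^{1/2-\nu},\qquad-1<b\le\frac{\nu+1/2}{\nu-1/2}<2.$$
Therefore $m_\nu(0)-m_\nu^0(0)=-2\nu br_0^{2\nu}/(1+br_0^{2\nu})$. This tends to $0$ as $r_0\to0$, uniformly in $\nu$. ∎

Put $\varepsilon_0=1/(4C_0)$ and fix $r_0$ so that $\|\Lambda(0)\|\le\varepsilon_0/8$. Expand $\Lambda(\zeta)=\sum_l\Lambda_l\zeta^l$. By Lemma 2, for small $\rho$,
$$\ell:=\sum_{l\ge0}\|\Lambda_l\|\,\|\kappa^2\|^l\le\varepsilon_0/4.$$

For the lowest channel define
$$\lambda(\kappa^2)=\frac{m_{1/2}(\kappa^2)\cosh\kappa-\kappa\sinh\kappa}{\cosh\kappa-m_{1/2}(\kappa^2)\,\kappa^{-1}\sinh\kappa}.$$
It is chosen so that $\cosh\kappa r+\lambda\kappa^{-1}\sinh\kappa r$ has logarithmic derivative $m_{1/2}(\kappa^2)$ at $r=1$. The function $\lambda$ is holomorphic near $0$ and $\lambda(0)=0$. Hence $\|\lambda(\kappa^2)\|\le C\rho$ in $\mathcal A$ for small $\rho$.

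### 4.4. Reduction to a matrix

Let $Y$ be the Banach space of potentials $W(r\sigma)=\sigma\cdot N(r)\sigma$, $\sigma\in\mathbb S^{d-1}$, where $N(r)$ is a complex symmetric matrix that vanishes for $r<1$. Each $W(r)$ is even in $\sigma$, so it acts on $\mathfrak h$. The norm is
$$\|W\|_Y=\int\|W(r)\|_\infty\,\omega(r)\,dr+\operatorname{ess\,sup}_r\|W(r)\|_\infty\,\omega(r).$$
Put $dQ(r)=\Lambda(\kappa^2)\,\delta_1(dr)+W(r)\,dr$. Define $\Phi(W)=\sum_{n\ge1}(-1)^{n-1}\Phi_n$, where
$$\Phi_n=\int e^{-\kappa(r_1+r_n)}\,P\,dQ(r_1)\,g_\kappa(r_1,r_2)\,dQ(r_2)\cdots g_\kappa(r_{n-1},r_n)\,dQ(r_n)\,P.$$

**Lemma 5.** The map $\Phi$ is holomorphic from $\{\|W\|_Y<\varepsilon_0\}$ to the symmetric $d\times d$ matrices over $\mathcal A$, and is bounded uniformly in $\rho$. Moreover, $\Phi(0)=0$ and
$$\Phi'(0)W=\int e^{-2\kappa r}\,PW(r)P\,dr.$$

*Proof.* Insert Lemma 3 and the power series of $\Lambda$. Each entry of $\Phi_n$ becomes a superposition of sequences $\kappa^{2l}e^{-\kappa T}$, with $T=r_1+r_n+s_1+\dots+s_{n-1}$. Here $s_i$ is the time variable of the $i$-th kernel.

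Let $r_{i_*}$ be the largest of the $r_i$. Then
$$\omega(T)\le4\,\omega(r_{i_*})\prod_{i<n}\Big(1+\frac{s_i}{\max(r_i,r_{i+1})}\Big)^2,\qquad\prod_{i<n}\min(r_i,r_{i+1})\le\prod_{i\ne i_*}r_i.$$
By (4.2) and $r\le\omega(r)$, each entry of $\Phi_n$ has $\mathcal A$-norm at most
$$4C_0^{n-1}\big(\omega(1)\ell+\|W\|_Y\big)^n\le4C_0^{-1}2^{-n}.$$
So $\Phi$ is a uniformly convergent series of bounded polynomials in $W$.

Each factor is symmetric for the bilinear form $\int fg\,d\sigma$, so reversing the order of the variables shows that $\Phi_n$ is symmetric. Since $P\Lambda=\Lambda P=0$, the terms with $n\ge2$ are at least quadratic in $W$. This gives the formulas for $\Phi(0)$ and $\Phi'(0)$. ∎

**Lemma 6.** If the matrix $(\kappa_j+\lambda(\kappa_j^2))I+\Phi(W)_j$ is singular, then $-\kappa_j^2$ is an eigenvalue of $-\Delta+U+W$.

*Proof.* Drop the index $j$, and let $y\ne0$ lie in the kernel of this matrix. Since $\|g_\kappa(r,r')\|\le C_0r'$, the equation
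$$u(r)=e^{-\kappa r}y-\int g_\kappa(r,r')\,dQ(r')\,u(r')$$
has a bounded solution, given by its Neumann series. We have $Wu\in L^2$, and $\Lambda u(1)\delta_1$ lies in the dual of the form domain of $L$. Hence $u-e^{-\kappa r}y$ lies in that form domain. Consequently $\psi=r^{-(d-1)/2}u$ belongs to $H^1(\{|x|>1\})$ and solves $(-\Delta+U+W+\kappa^2)\psi=0$ there.

In a channel $\nu>2$ we have $u'(1-)=m_\nu^0u(1)$ and $u'(1+)-u'(1-)=(m_\nu-m_\nu^0)u(1)$. In the lowest channel the derivative does not jump, and for $r\le1$,
$$Pu(r)=e^{-\kappa r}y-\frac{\sinh\kappa r}\kappa\,\Phi(W)y=\Big(\cosh\kappa r+\lambda\frac{\sinh\kappa r}\kappa\Big)y.$$
Thus $u'(1+)=m_\nu(\kappa^2)u(1)$ in every channel, and $Pu(1)\ne0$.

Extend $\psi$ to the unit ball as the odd solution of the Dirichlet problem for $-\Delta+U+\kappa^2$ with the same trace. This is possible because $|\kappa|^2\le\rho^2<\zeta_1$. The normal derivatives agree in each channel. So $\psi$ is a nonzero weak solution in $H^1(\mathbb R^d)$, and hence an eigenfunction. ∎

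### 4.5. Solving the matrix equation

For $W=\sigma\cdot N\sigma$, integration over the sphere gives
$$PWP=\frac{2N+(\operatorname{tr}N)I}{d+2}.$$
This is a bijection of the symmetric matrices. By (4.1), every symmetric matrix $F$ over $\mathcal A$ therefore equals $\Phi'(0)W$ for some $W$ with $\|W\|_Y\le C_1\|F\|$.

By Lemma 5 and Cauchy's estimates, $\Phi-\Phi'(0)$ has Lipschitz constant at most $1/(2C_1)$ on a ball of radius $\varepsilon_1$ independent of $\rho$. Suppose that $2C_1\|F\|<\varepsilon_1$. Starting from $W_0=0$, choose $W_{n+1}$ with
$$\Phi'(0)(W_{n+1}-W_n)=F-\Phi(W_n),\qquad\|W_{n+1}-W_n\|_Y\le C_1\|F-\Phi(W_n)\|.$$
The residual is at least halved at each step. So the $W_n$ stay in the ball and converge to a solution of $\Phi(W)=F$.

Let $e=(1,i,0,\dots,0)$, so that $e\cdot e=0$ and $e\cdot\bar e=2$. Put $\eta=\sqrt\rho$ and
$$F=-\lambda(\kappa^2)I+\eta\,ee^T+\frac{\kappa^2}{4\eta}\,\bar e\bar e^T.$$
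By Lemma 2, $\|F\|\le C\sqrt\rho$. Fix $\rho=\rho(d)$ small enough for all the requirements above, and solve $\Phi(W)=F$. The matrix in Lemma 6 is then
$$\kappa_jI+\eta\,ee^T+\frac{\kappa_j^2}{4\eta}\,\bar e\bar e^T.$$
For every $j$, it annihilates the nonzero vector $2\eta e-\kappa_j\bar e$. Hence every $-\kappa_j^2$ is an eigenvalue for $V=U+W$. Finally, $|V|\le C_d(1+|x|)^{-2}$, because $|W|\le\varepsilon_1/\omega$ and $\rho$ is now fixed. ∎

## 5. Proof of Theorem C

**Step 1: reduction to a matrix.** Let $X$ be the space of odd functions in $\dot H^1(\mathbb R^d)$. Choose a smooth radial $\phi>0$ with $\phi=1$ near $0$ and $\phi=r^{-d}$ for $r\ge1$. Put
$$U=\frac{\phi''+(d+1)\phi'/r}{\phi}\in C_c^\infty.$$
The functions $\psi_y=\phi\,(y\cdot x)$, $y\in\mathbb C^d$, lie in $X\cap L^2$ and solve $(-\Delta+U)\psi_y=0$. The ground state representation in each channel shows that the form of $-\Delta+U$ is nonnegative on $X$, with kernel exactly $\{\psi_y\}$.

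Choose a radial $0\le\chi\in C_c^\infty(\{|x|<1\})$ such that $J\psi:=\int x\,\chi\psi\,dx$ satisfies $J\psi_y=y$. The form of $B=-\Delta+U+J^*J$ is positive definite and is a compact perturbation of the Dirichlet form. It is therefore coercive on $X$.

For $\kappa\ge0$ and even $W$ with small $L^{d/2}$ norm, the Lax–Milgram theorem gives uniformly bounded operators
$$G_W(\kappa)=(B+W+\kappa^2)^{-1}:X^*\to X,$$
holomorphic in $W$. Define the complex symmetric matrix
$$\mathsf M_W(\kappa)=I-JG_W(\kappa)J^*.$$
Suppose that $\kappa>0$ and $\mathsf M_W(\kappa)y=0$ with $y\ne0$. Then $\psi=G_W(\kappa)J^*y$ satisfies $J\psi=y$. Hence $\psi$ is an eigenfunction of $-\Delta+U+W$ with eigenvalue $-\kappa^2$.

By rotational symmetry, $\mathsf M_0(\kappa)=f(\kappa)I$. Since $B^{-1}J^*y=\psi_y$, we have $f(0)=0$, and the spectral theorem gives $0\le f(\kappa)|y|^2\le\kappa^2\|\psi_y\|_{L^2}^2$.

**Step 2: a Jordan block at zero energy.** Choose an orthonormal basis $e_1,\dots,e_d$ of $\mathbb C^d$ with $\bar e_j=e_{d+1-j}$. The maps $\mathcal R_te_j=e^{i(2j-d-1)t}e_j$ are real rotations. The shift defined by $Se_j=e_{j+1}$ and $Se_d=0$ equals $\sum_{j<d}e_{j+1}e_{d+1-j}^T$. It is symmetric and traceless, and $\mathcal R_tS\mathcal R_t^{-1}=e^{2it}S$.

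Put $W_0=\chi\,(x\cdot Sx)$ and expand $\mathsf M_{\eta W_0}(\kappa)=\sum_n\eta^n\mathsf M^{(n)}(\kappa)$. Rotational covariance gives $\mathcal R_t\mathsf M^{(n)}\mathcal R_t^{-1}=e^{2int}\mathsf M^{(n)}$. So $\mathsf M^{(n)}$ maps $e_j$ to a multiple of $e_{j+n}$, or to $0$ if $j+n>d$. Also, $\mathsf M^{(1)}(0)=\int W_0\phi^2\,xx^T\,dx$ is a nonzero multiple of $S$.

For small $\eta>0$, write $G=G_{\eta W_0}$ and $\mathsf M=\mathsf M_{\eta W_0}$. Then $\mathsf M(\kappa)$ is triangular in the basis $(e_j)$, and $\mathsf M(0)$ has kernel $\mathbb Ce_d$. Since $\mathsf M(0)$ is symmetric,
$$\det\mathsf M(\kappa)=f(\kappa)^d=O(\kappa^{2d}),\qquad\operatorname{adj}\mathsf M(0)=c_*\,e_de_d^T,\quad c_*\ne0. \tag{5.1}$$

**Step 3: the far field.** Define the vector-valued function $\Psi_\kappa$ by $G(\kappa)J^*y=y\cdot\Psi_\kappa$. As $\kappa\to0$, it converges weakly in $X$ to $\Psi_0$. The function $(-\Delta+\kappa^2)\Psi_\kappa$ is odd and supported in the unit ball. By the equation and Rellich's theorem, it converges in $L^2$.

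Let $\Gamma_t$ be the Green function of $-\Delta+t^2$. Use $\Gamma_{t/R}(x)=R^{2-d}\Gamma_t(x/R)$ and Taylor's formula; the zeroth-order term vanishes by oddness. For fixed $t>0$ and $R\to\infty$ we get, uniformly on $\Omega=\{1<|x|<2\}$,
$$\Psi_{t/R}(Rx)=O(R^{1-d}),\qquad R^{d-1}\,e_d\cdot\Psi_{t/R}(Rx)\to b\cdot\nabla\Gamma_t(x). \tag{5.2}$$
Here $b=\int x\,\Delta(e_d\cdot\Psi_0)\,dx$. For $\eta=0$ we have $e_d\cdot\Psi_0=(e_d\cdot x)/r^d$ for $r\ge1$, so $b\ne0$. By continuity we can fix a small $\eta>0$ with $b\ne0$. Set $V_0=U+\eta W_0$.

**Step 4: a distant perturbation.** The even functions $(b\cdot\nabla\Gamma_j)^2$, $j=1,\dots,N$, are real analytic away from $0$ and have distinct exponential decay rates. They are therefore linearly independent on $\Omega$. Choose even $w_i\in C_c^\infty(\Omega)$ with
$$c_*\int w_i\,(b\cdot\nabla\Gamma_j)^2=\delta_{ij}.$$
For $\zeta\in\mathbb C^N$ put
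$$W=R^{-2}\sum_i\zeta_iw_i(x/R),\qquad F_R(\zeta)=\big(R^d\det\mathsf M_{\eta W_0+W}(j/R)\big)_{j=1}^N.$$
Since $\|W\|_{L^{d/2}}\le C|\zeta|$, the map $F_R$ is holomorphic on a ball independent of $R$. The resolvent identity gives
$$\mathsf M_{\eta W_0+W}-\mathsf M=JG\,(W-WG_{\eta W_0+W}W)\,GJ^*.$$
By the Hölder and Sobolev inequalities and (5.2), the norm of this matrix is at most
$$C|\zeta|\,\|\Psi_{j/R}\|^2_{L^{2d/(d-2)}(R\Omega)}\le C|\zeta|R^{-d}.$$
Together with (5.1), this shows that $F_R$ is uniformly bounded and that $F_R(0)=O(R^{-d})$. By (5.1) and (5.2),
$$\partial_{\zeta_i}F_R(0)_j=R^{2d-2}\int w_i(x)\,\Psi_{j/R}(Rx)\cdot\operatorname{adj}\mathsf M(j/R)\,\Psi_{j/R}(Rx)\,dx\longrightarrow\delta_{ij}.$$

For large $R$, Cauchy's estimates and the inverse function theorem give a zero $\zeta=O(R^{-d})$ of $F_R$. Then $-\Delta+V_0+W$ has the eigenvalues $-j^2/R^2$ for $j=1,\dots,N$. Moreover, $|W|\le C_NR^{-d-2}1_{R\Omega}$, which is at most $\varepsilon\langle x\rangle^{-d-1}$ for large $R$. ∎

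## 6. Proof of Theorems A(2) and D(2)

Take $t_j=j^{-1}\log^{-2}(j+1)$ in Theorem B. With $k_0=0$ we obtain $\sum_{E_j<0}|E_j|^\alpha=\infty$ for every $\alpha<1/2$. Together with Theorem C, this proves Theorem A(2).

Now assume (1.2). A real potential made of $N$ distant copies of one well has at least $N$ eigenvalues below a fixed negative number. Hence $\alpha\ge\gamma$. If $\gamma<1/2$, then $d\ge2$, and the preceding example gives $\alpha\ge1/2$. The same sequence with $k_0=1$ gives $\beta\ge1$.

It remains to prove
$$\beta\ge1+b+\Big(\gamma-\frac{1+b}2\Big)\frac\alpha\gamma\qquad\text{for }b\in\{0,d-1\}. \tag{6.1}$$

**Proposition 7.** Let $b\in\{0,d-1\}$, $\alpha>1/2$ and $\varepsilon>0$. For all large $L$ there is a potential with
$$|V|\le L^{\varepsilon-1},\qquad|\operatorname{supp}V|\le CL^{(d+1+b)/2},\qquad\sum_{\theta(E_j)\ge1/(2L)}|E_j|^\alpha\theta(E_j)\ge cL^b.$$
The constants $c,C>0$ do not depend on $L$.

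To deduce (6.1), apply the proposition with $\alpha+s$ in place of $\alpha$, where $s=1+|\beta|$. Since $\delta(E_j)\le\|V\|_\infty$, the eigenvalues in the sum satisfy
$$|E|^{\alpha+s}\theta=|E|^\alpha\theta^\beta\,\delta^s\theta^{1-\beta-s}\le CL^{\beta-1+\varepsilon s}|E|^\alpha\theta^\beta.$$
Thus (1.2) gives
$$L^{1+b-\beta-\varepsilon s}\le CL^{(\varepsilon q-\gamma+(1+b)/2)\alpha/\gamma}.$$
Letting $L\to\infty$ and then $\varepsilon\to0$ yields (6.1).

*Proof of Proposition 7.* Fix an integer $N>d+1$ with $(d+1)/(N-d-1)<\varepsilon$. Constants may depend on $N$. We will choose disjoint sets $T_1,\dots,T_N$ with union $T$, and put
$$W_\zeta=\sum_i\zeta_i1_{T_i},\qquad V_\zeta=L^{\varepsilon-1}W_\zeta,\qquad K_\zeta(z)=W_\zeta R_0(z)1_T.$$
The $\zeta_i$ are independent and uniformly distributed on the unit circle. Consider the points
$$z=k^2,\qquad 1\le|k|\le2,\qquad\arg k=1/(2L). \tag{6.2}$$

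*Claim.* The sets can be chosen with $|T|\le CL^{(d+1+b)/2}$ and with the following property. There are at least $cL^b$ mutually orthogonal reducing subspaces for the operators $K_\zeta(z)$, on each of which the coefficient of $\zeta_1\cdots\zeta_N$ in $\operatorname{tr}K_\zeta(z)^N$ has modulus at least $cL^{N-2}$.

If $G$ is the resolvent kernel on the subspace in question, this coefficient is
$$\sum_{\pi\in S_N}\int_{T_1\times\dots\times T_N}\prod_{i=1}^NG(x_{\pi(i)},x_{\pi(i+1)})\,dx,\qquad\pi(N+1):=\pi(1). \tag{6.3}$$

*Tubes ($b=0$).* We use the whole space $L^2(\mathbb R^d)$. Write $x=(s,x')\in\mathbb R\times\mathbb R^{d-1}$. For small $\eta>0$, let $T_i=I_i\times\{|x'|\le\eta L^{1/2}\}$, where
$$I_i=[2iL,(2i+1)L]\quad(1<i<N),\qquad I_i=[2iL,2iL+1]\quad(i=1,N).$$
For $x_i\in T_i$ and $x_j\in T_j$ with $i\ne j$, we have $|x_i-x_j|=|s_i-s_j|+O(\eta^2)$. The Hankel asymptotics give
$$G(x_i,x_j)=c_dk^{(d-3)/2}\,\frac{e^{ik|s_i-s_j|}}{|s_i-s_j|^{(d-1)/2}}\,\big(1+O(\eta^2+L^{-1})\big).$$
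The exponentials have modulus comparable to $1$. Integrate in the transverse variables and divide (6.3) by a common factor of modulus comparable to $\eta^{N(d-1)}$. Each summand becomes
$$\int_{I_1\times\dots\times I_N}a_\pi(s/L)\,e^{ik\sum_j\sigma_js_j}\,ds+O\big((\eta^2+L^{-1})L^{N-2}\big).$$
Here $a_\pi$ is smooth and positive, $\sigma_1=-2$, $\sigma_N=2$, and the other $\sigma_j$ lie in $\{0,\pm2\}$.

If $\sigma_j\ne0$ for some $1<j<N$, one integration by parts bounds the integral by $CL^{N-3}$. Otherwise the integral equals
$$c_\pi L^{N-2}\int_{I_1}e^{-2iks}ds\int_{I_N}e^{2iks}ds+O(L^{N-3}),\qquad c_\pi>0.$$
This second case includes the identity permutation. The product of the two short integrals has modulus comparable to $|\sin k|^2\ge c$. The claim follows for small $\eta$ and large $L$.

*Shells ($b=d-1$, $d\ge2$).* Take $T_i=\{|x|\in I_i\}$, with the same intervals except that now $I_1=[2L,3L]$. Use the subspaces given by an orthonormal basis of spherical harmonics of degrees $l$ with $\nu=l+d/2-1\le L$. There are at least $cL^{d-1}$ of them.

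Put $f_\pm(r)=(\pi kr/2)^{1/2}H^{(1),(2)}_\nu(kr)$. The radial resolvent kernel in $L^2(dr)$ is
$$\frac i{2k}\,(f_++f_-)(r_<)\,f_+(r_>).$$
The Liouville–Green approximation [O, Chapter 6] gives, uniformly for $0\le\nu\le L$ and $r\in\bigcup I_i$,
$$f_\pm(r)=\Big(1-\frac{\nu^2}{k^2r^2}\Big)^{-1/4}e^{\pm i\Theta(r)}\big(1+O(L^{-1})\big),$$
where $\Theta'=(k^2-\nu^2/r^2)^{1/2}$ and $|\operatorname{Im}\Theta|\le C$. Hence, for $j<N$,
$$\Big|\int_{I_j}f_+f_-\Big|\asymp L,\qquad\int_{I_j}f_\pm^2=O(1),\qquad\Big|\int_{I_N}f_+^2\Big|\asymp1.$$
Expanding (6.3) gives $(i/2k)^N$ times a sum of products of these integrals. The terms that contain $f_+f_-$ for every $j<N$ are all equal and have size $L^{N-1}$. At least one occurs: for the identity permutation, take $f_-(r_j)f_+(r_{j+1})$ on each edge $(j,j+1)$ and $f_+(r_1)f_+(r_N)$ on the last edge. All other terms are $O(L^{N-2})$. This proves the claim.

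*From traces to eigenvalues.* Fix $z$ as in (6.2) and one of the subspaces. The trace is a polynomial of degree $N$ in $N$ variables. Its $L^2$ and $L^\infty$ norms on the torus are therefore comparable, and both dominate each coefficient. So, with probability at least $c$, the trace has modulus at least $cL^{N-2}$.

Let $\varrho$ be the spectral radius of $K_\zeta(z)$ on this subspace. On that event, Lidskii's theorem, Weyl's inequality and (2.2) give
$$cL^{N-2}\le\varrho^{N-d-1}\|K_\zeta\|_{d+1}^{d+1}\le C\varrho^{N-d-1}L^{2d}.$$
By the choice of $N$, it follows that $L^{\varepsilon-1}\varrho\ge2$ for large $L$.

Let $D_\zeta$ be the determinant for $V_\zeta$, of order $n=\lfloor\alpha+d/2\rfloor+1$. The law of $\zeta$ is invariant under multiplication by a common phase. Jensen's formula in that phase gives
$$\mathbb E\log|D_\zeta(z)|=\mathbb E\sum_i\log_+\big|L^{\varepsilon-1}\mu_i(K_\zeta(z))\big|.$$
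This is nonnegative for every $z$, and is at least $cL^b$ on the segment (6.2).

Average (2.4) over $\zeta$, with $\tau=1/L$. Fubini's theorem applies because $\log_+|D_\zeta|$ has an integrable majorant independent of $\zeta$. The measure $dm$ has an atom of mass at least $1/2$ on the ray containing the segment (6.2). Therefore
$$\mathbb E\sum_j|E_j|^\alpha h(\arg E_j)\ge cL^b.$$
Finally, $h(\arg E)\le C\theta(E)$, and $h(\arg E)=0$ unless $\theta(E)\ge1/(2L)$. So some $\zeta$ gives the required potential. ∎

This completes the proof of Theorem D.

## References

[AAD] A. A. Abramov, A. Aslanyan, E. B. Davies, *Bounds on complex eigenvalues and resonances*, J. Phys. A 34 (2001), 57–72.

[BC] S. Bögli, J.-C. Cuenin, *Counterexample to the Laptev–Safronov conjecture*, Comm. Math. Phys. 398 (2023), 1349–1370.

[BGK] A. Borichev, L. Golinskii, S. Kupin, *A Blaschke-type condition and its application to complex Jacobi matrices*, Bull. Lond. Math. Soc. 41 (2009).

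[BP1] S. Bögli, S. Petpradittha, *Optimal Lieb–Thirring type inequalities for Schrödinger and Jacobi operators with complex potentials*, arXiv:2510.02288.

[BP2] S. Bögli, S. Petpradittha, *On the discrete spectrum of non-selfadjoint operators: a counterexample*, arXiv:2602.02359.

[BPS] S. Bögli, S. Petpradittha, F. Štampach, *On Lieb–Thirring inequalities for multidimensional Schrödinger operators with complex potentials* (2025).

[BS] S. Bögli, F. Štampach, *On Lieb–Thirring inequalities for one-dimensional non-self-adjoint Jacobi and Schrödinger operators*, J. Spectr. Theory 11 (2021), 1391–1413.

[C1] T. Christiansen, *Schrödinger operators with complex-valued potentials and no resonances*, Duke Math. J. 133 (2006).

[C2] T. Christiansen, *Several complex variables and the distribution of resonances in potential scattering*, Comm. Math. Phys. 259 (2005).

[CF] J.-C. Cuenin, R. L. Frank, *Open problem: Violation of locality for Schrödinger operators with complex potentials*, arXiv:2409.11285.

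[CT] J. Cheeger, M. Taylor, *On the diffraction of waves by conical singularities. I*, Comm. Pure Appl. Math. 35 (1982).

[DHK] M. Demuth, M. Hansmann, G. Katriel, *On the discrete spectrum of non-selfadjoint operators*, J. Funct. Anal. 257 (2009).

[F1] R. L. Frank, *Eigenvalue bounds for Schrödinger operators with complex potentials*, Bull. Lond. Math. Soc. 43 (2011), 745–750.

[F2] R. L. Frank, *Eigenvalue bounds for Schrödinger operators with complex potentials. III*, Trans. Amer. Math. Soc. 370 (2018), 219–240.

[FLLS] R. L. Frank, A. Laptev, E. H. Lieb, R. Seiringer, *Lieb–Thirring inequalities for Schrödinger operators with complex-valued potentials*, Lett. Math. Phys. 77 (2006), 309–316.

[FS] R. L. Frank, J. Sabin, *Restriction theorems for orthonormal functions, Strichartz inequalities, and uniform Sobolev estimates*, Amer. J. Math. 139 (2017), 1649–1691.

[MS] H. Mizutani, N. M. Schiavone, *Keller-type bounds for Dirac operators perturbed by rigid potentials*, arXiv:2108.12854.

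[O] F. W. J. Olver, *Asymptotics and Special Functions*, Academic Press, 1974.

[P] B. S. Pavlov, *On a non-selfadjoint Schrödinger operator. II*, Probl. Mat. Fiz. 2 (1967).

[S] B. Simon, *Trace Ideals and Their Applications*, 2nd ed., Amer. Math. Soc., 2005.

[W] G. N. Watson, *A Treatise on the Theory of Bessel Functions*, 2nd ed., Cambridge Univ. Press, 1944.
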